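\documentclass{amsart}

\usepackage{amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\wind}{{\rm wind}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\Tmin}{T_{\rm min}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Systolic inequalities from fillings]{Systolic inequalities for Reeb flows from negative definite fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

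\begin{abstract}
We prove a systolic inequality in dimension three which holds for all contact forms, and whose constant is a Chern number of a filling. If a contact rational homology sphere bounds a negative definite Liouville domain $W$ with $c_1(W)^2\neq0$, then every contact form has closed Reeb orbits with negative extremal winding number. Among these orbits, the infimum of the ratio between the period and the absolute value of the winding number is at most $\sqrt{\vol/|c_1(W)^2|}$. The constant is optimal on every standard lens space $L(p,q)$ with $q\neq p-1$.

As an application, the systolic ratio is bounded on dynamically convex contact forms on $S^3/\Gamma$, for every finite group $\Gamma\subset U(2)$ acting freely and not contained in $SU(2)$. Pu's inequality is the special case of geodesic flows on $L(4,1)$. The theorem gives no information on $S^3$ and $\R P^3$.
\end{abstract}

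\maketitle

\section{Introduction}

\subsection{Systolic geometry and Symplectic Dynamics}

Closed Reeb orbits of low Conley-Zehnder index organize dynamically convex flows in dimension three. Hofer, Wysocki and Zehnder~\cite{convex} found one bounding a disk-like global surface of section on $S^3$. Hryniewicz and Salom\~ao~\cite{HS} found an elliptic-parabolic one on $\R P^3$, and lens spaces were studied in~\cite{HLS}. In~\cite{convex,HS} the period of the orbit is estimated by means of an ellipsoid enclosing the energy level. This estimate depends on how the level sits in $\R^4$. The aim of this paper is to find orbits of low index whose periods are controlled by the contact volume alone.

Consider the systolic ratio
\[
\frac{\Tmin(\lambda)^2}{\vol(\lambda)},\qquad \vol(\lambda)=\int_M\lambda\wedge d\lambda,
\]
of a contact form $\lambda$ on a closed $3$-manifold $M$, where $\Tmin(\lambda)$ is the least period of a closed Reeb orbit. Its study was begun by \'Alvarez Paiva and Balacheff~\cite{APB}. Zoll contact forms are local maximizers, by work of Abbondandolo, Bramham, Hryniewicz and Salom\~ao~\cite{ABHS1}, Benedetti and Kang~\cite{BK}, and Abbondandolo and Benedetti~\cite{AB}. Globally the picture is very different. The ratio is unbounded on every closed contact $3$-manifold~\cite{ABHS3}, even among Bott-integrable forms~\cite{GHS}. Upper bounds are known for special classes of flows, such as geodesic flows~\cite{Pu,Iv}, convex energy levels, and flows with a circle symmetry~\cite{Vi}. Chaidez and Tanny~\cite{CT} have recently related Pu's inequality to Viterbo's conjecture for convex domains with finite symmetry.

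In~\cite{ABHS2} contact forms on $S^3$ with large systolic ratio are constructed, and they have orbits of very negative index. The dynamically convex examples found there only reach ratios close to $2$. This suggests three questions.
\begin{itemize}
\item[a)] Does a lower bound on the indices of the closed orbits imply an upper bound on the systolic ratio?
\item[b)] Does an arbitrary contact form have a closed orbit whose period is controlled by its index and by the volume?
\item[c)] What determines the best constant?
\end{itemize}
We answer a) and b) affirmatively for all contact rational homology spheres having a negative definite Liouville filling with non-torsion first Chern class. No symmetry, convexity, non-degeneracy or closeness to a model is assumed. The constant is the Chern number $c_1^2$ of the filling, and for lens spaces we show that this answers c).

The method needs $c_1^2\neq0$. In particular, we do not decide whether dynamical convexity bounds the systolic ratio on $S^3$, on $\R P^3$, or on the other quotients of $S^3$ by subgroups of $SU(2)$.

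\subsection{Main results}

Throughout the paper $(M,\xi)$ is a closed, connected, co-oriented contact $3$-manifold with $H_1(M;\Q)=0$. For a contact form $\lambda$ defining $\xi$, we write $\P(\lambda)$ for the set of closed Reeb orbits $P=(x,T)$, iterates included, and $T(P)=T$ for the period.

Let $\beta$ be a homotopy class of symplectic trivializations of $\xi$ along $P$. Then $P$ has a Conley-Zehnder index $\mu_{CZ}(P,\beta)$, extended lower semicontinuously to degenerate orbits, and a transverse rotation number $\rho(P,\beta)$. The integer
\[
\wind^{<0}(P,\beta)=\lfloor\mu_{CZ}(P,\beta)/2\rfloor
\]
is the winding number of the largest negative eigenvalue of the asymptotic operator~\cite{props2}.

The dependence on $\beta$ can be removed. For some $N\geq1$ the complex line bundle $\xi^{\otimes N}$ has a nowhere vanishing section, which is unique up to homotopy since $H^1(M;\Z)=0$. Let $w(P,\beta)\in\frac1N\Z$ be $1/N$ times the winding number of this section along $P$ with respect to $\beta^{\otimes N}$.

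\begin{definition}
The \emph{extremal winding number} and the \emph{rotation number} of $P$ are
\[
\wind(P)=\wind^{<0}(P,\beta)-w(P,\beta),\qquad \rho(P)=\rho(P,\beta)-w(P,\beta).
\]
\end{definition}

These numbers depend neither on $\beta$ nor on $N$. They satisfy $\rho(P^k)=k\rho(P)$ and
\begin{equation}\label{wind_rho}
\rho(P)-1\leq\wind(P)\leq\rho(P).
\end{equation}
If $P$ is contractible then they agree with the invariants computed in a trivialization coming from a capping disk.

\begin{definition}
A \emph{negative definite filling} of $(M,\xi)$ is a connected Liouville domain $W$ with contact boundary $(M,\xi)$, such that $b_1(W)=0$ and the intersection form of $W$ is negative definite. We set
\[
\kappa(W)=-c_1(W)^2\in\Q_{\geq0},
\]
where the square is computed through the isomorphism $H^2(W,M;\Q)\simeq H^2(W;\Q)$.
\end{definition}

Thus $\kappa(W)>0$ exactly when $c_1(W)$ is not torsion. Our main result is the following inequality.

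\begin{theorem}\label{main1}
Let $W$ be a negative definite filling of $(M,\xi)$, and let $\lambda$ be any contact form defining $\xi$. If $\Lambda>0$ satisfies
\begin{equation}\label{hyp}
T(P)\geq-\Lambda\,\wind(P)\qquad\forall P\in\P(\lambda),
\end{equation}
then
\[
\vol(\lambda)\geq\kappa(W)\,\Lambda^2 .
\]
Equivalently, if $\kappa(W)>0$ then $\lambda$ has closed orbits with $\wind(P)<0$, and
\[
\inf_{\wind(P)<0}\ \frac{T(P)}{|\wind(P)|}\ \leq\ \sqrt{\frac{\vol(\lambda)}{\kappa(W)}}.
\]
\end{theorem}

The theorem applies to the link of every normal surface singularity which is a rational homology sphere. The link carries a canonical contact structure, and by Bogomolov and de Oliveira~\cite{BdO} the minimal resolution deforms to a Stein filling of it. This filling is negative definite, and $\kappa=-K^2$ where $K$ is the canonical class.

For instance, let $L(p,q)$ be the quotient of $S^3\subset\C^2$ by the group generated by $(z_1,z_2)\mapsto(e^{2\pi i/p}z_1,e^{2\pi iq/p}z_2)$, with its standard contact structure $\xi_0$. The minimal resolution is a chain of spheres of self-intersections $-b_1,\dots,-b_r$, where $p/q=b_1-1/(b_2-\cdots)$ and $b_i\geq2$. One finds
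\begin{equation}\label{kappa_pq}
\kappa(p,q)=\sum_{i=1}^r(b_i-2)-2+\frac{q+q'+2}{p},
\end{equation}
where $0<q'<p$ and $qq'\equiv1$ mod $p$. This number is positive unless $q=p-1$. Our second result says that it cannot be improved.

\begin{theorem}\label{main2}
Let $1\leq q\leq p-2$ with $\gcd(p,q)=1$, and let $\epsilon>0$. There is a dynamically convex contact form $\lambda$ on $(L(p,q),\xi_0)$ which satisfies~\eqref{hyp} with $\Lambda=1$ and has $\vol(\lambda)<\kappa(p,q)+\epsilon$.
\end{theorem}

The answer to question a) follows at once from Theorem~\ref{main1}.

\begin{corollary}\label{coro_rot}
Let $W$ be a negative definite filling of $(M,\xi)$ with $\kappa(W)>0$, and let $s\geq0$. If $\rho(P)\geq-s\,T(P)/\Tmin(\lambda)$ for all $P\in\P(\lambda)$, then
\[
\frac{\Tmin(\lambda)^2}{\vol(\lambda)}\leq\frac{(1+s)^2}{\kappa(W)}.
\]
\end{corollary}

\begin{proof}
By~\eqref{wind_rho} we have $-\wind(P)\leq1-\rho(P)\leq(1+s)T(P)/\Tmin(\lambda)$. Hence~\eqref{hyp} holds with $\Lambda=\Tmin(\lambda)/(1+s)$.
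\end{proof}

On these manifolds, therefore, negative rotation is the only way to make the systolic ratio large. For singularities the bound is uniform.

\begin{corollary}\label{coro_sing}
Let $(M,\xi)$ be the link of a normal surface singularity which is neither smooth nor Du Val, and assume $H_1(M;\Q)=0$. If all closed orbits of a contact form $\lambda$ defining $\xi$ have $\rho\geq0$, then $\Tmin(\lambda)^2\leq3\,\vol(\lambda)$.
\end{corollary}

\begin{proof}
It suffices to show that $-K^2\geq1/3$. The minimal resolution has an exceptional curve $E$ with $K\cdot E>0$. Write $b=-E\cdot E$. The Cauchy-Schwarz inequality gives $-K^2\geq(K\cdot E)^2/b$. By adjunction, either $K\cdot E=b-2$ with $b\geq3$, or $K\cdot E\geq b$. In both cases $(K\cdot E)^2/b\geq1/3$.
\end{proof}

\begin{remark}
No complex or Seifert structure on $M$ is needed. Legendrian surgery along a knot in $S^3$ with $tb\leq0$ produces a negative definite filling with $\kappa={\rm rot}^2/(1-tb)$, see~\cite{Go}. Stabilizing a hyperbolic knot many times with the same sign, one obtains hyperbolic $3$-manifolds for which $\kappa$ is arbitrarily large.
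\end{remark}

\begin{remark}
Theorem~\ref{main1} can also be read as a restriction on fillings. Every contact form satisfies~\eqref{hyp} for some $\Lambda>0$, since rotation numbers grow at most linearly with the period. One such form then gives $c_1(W)^2\geq-\vol(\lambda)/\Lambda^2$ for all negative definite fillings. Lower bounds for $c_1^2$ of Stein fillings, without this dynamical meaning, are due to Stipsicz~\cite{St}. If some form has $\wind(P)\geq0$ for all $P$, then $c_1(W)$ must be torsion. For resolutions of singularities, the relation between Reeb orbits of low index and discrepancies was discovered by McLean~\cite{Mc}.
\end{remark}

The proof of Theorem~\ref{main1} rests on three known tools. The first is the Weyl law for embedded contact homology~\cite{CGHR}, which Hutchings~\cite{Hmean} used to find orbits of small mean action. The second is the non-vanishing of the monopole Floer maps of negative definite cobordisms~\cite{KM,KMOS}. The third is Hutchings' notion of a tame cobordism~\cite{Hbeyond}.

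We apply them in the homology classes Poincar\'e dual to $-t\,c_1(W)$, for large $t$. We obtain a holomorphic current in the completed filling with Chern number $t\kappa$ and action asymptotically at most $t\sqrt{\kappa\vol(\lambda)}$. After a modification of the contact form which lowers no winding number, all components of the current have non-positive Fredholm index. The index formula then forces the asymptotic limits to have total winding number at most $-t\kappa$.

\subsection{Application to dynamically convex Reeb flows}

A contact form on $M$ is dynamically convex if all its contractible closed orbits have $\mu_{CZ}\geq3$, see~\cite{convex}. Let $\Gamma\subset U(2)$ be a finite group acting freely on $S^3$. The quotient $(S^3/\Gamma,\xi_0)$ is the link of $\C^2/\Gamma$, and this singularity is smooth or Du Val exactly when $\Gamma\subset SU(2)$. Write $\kappa(\Gamma)=-K^2$ for its minimal resolution.

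\begin{theorem}\label{thm_convex}
If $\Gamma\not\subset SU(2)$, then every dynamically convex contact form $\lambda$ on $(S^3/\Gamma,\xi_0)$ satisfies
\[
\frac{\Tmin(\lambda)^2}{\vol(\lambda)}\leq\frac1{\kappa(\Gamma)}\left(1-\frac2{|\Gamma|}\right)^2<3 .
\]
\end{theorem}

\begin{proof}
Set $N=|\Gamma|\geq3$. The bundle $\xi_0^{\otimes N}$ is trivial, and $P^N$ is contractible for every $P\in\P(\lambda)$. Dynamical convexity gives $\rho(P^N)>1$, so $\rho(P)>1/N$. The number $\lceil\rho(P,\beta)\rceil-w(P,\beta)$ belongs to $\frac1N\Z$ and is at least $\rho(P)$. Hence it is at least $2/N$. By~\eqref{wind_bounds} below, $\wind(P)\geq2/N-1$. Now apply Theorem~\ref{main1} with $\Lambda=\Tmin(\lambda)/(1-2/N)$. The last inequality follows from $\kappa(\Gamma)\geq1/3$.
\end{proof}

This covers all lens spaces $L(p,q)$ with $q\neq p-1$. For $q=1$ the bound is $1/p$, the systolic ratio of the standard form. For other groups we do not claim that the bound of Theorem~\ref{thm_convex} is optimal.

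\subsection{Application to Finsler geodesic flows}

To see what Theorem~\ref{main1} says in a classical situation, we derive from it the inequality of Pu~\cite{Pu}, which was extended to Finsler metrics by Ivanov~\cite{Iv}.

\begin{corollary}
Let $F$ be a Finsler metric on $\R P^2$, and let $\ell$ be the least length of a non-contractible closed geodesic. Then the Holmes-Thompson area of $F$ is at least $2\ell^2/\pi$.
\end{corollary}

\begin{proof}
The geodesic flow is a Reeb flow on $(L(4,1),\xi_0)$, with contact volume equal to $2\pi$ times the area. By~\eqref{kappa_pq}, $\kappa(4,1)=1$. The line field tangent to the fibers of the unit tangent bundle trivializes $\xi_0^{\otimes2}$. By the Jacobi equation, the linearized flow crosses this line field only in the positive direction.

If $P$ lies over a contractible geodesic, then the line field is orientable along $P$, and a vector tangent to the fiber turns by a positive angle relative to it. Hence $\wind(P)\geq0$. If the geodesic is not contractible, then $\wind(P)\in\frac12+\Z$ and $\rho(P)=\frac12\rho(P^2)\geq0$. By~\eqref{wind_rho}, $\wind(P)\geq-\frac12$. So~\eqref{hyp} holds with $\Lambda=2\ell$, and the contact volume is at least $4\ell^2$.
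\end{proof}

\section{Preliminaries}

\subsection{Invariants of the linearized flow}

Represent the linearized flow along $P$ by a path of symplectic matrices, using a trivialization in class $\beta$. Let $\mathcal I$ be the set of angles, measured in turns, swept by non-zero vectors during one period. It is a compact interval of length less than $1/2$. For small $\epsilon>0$ one has $\mu_{CZ}(P,\beta)=2k$ if $k\in\mathcal I-\epsilon$, and $\mu_{CZ}(P,\beta)=2k+1$ if $\mathcal I-\epsilon\subset(k,k+1)$, see~\cite{fols,HS}. In the first case $\rho(P,\beta)=k$, and in the second $\rho(P,\beta)\in(k,k+1]$. Therefore
\begin{equation}\label{wind_bounds}
\lceil\rho(P,\beta)\rceil-1\leq\wind^{<0}(P,\beta)\leq\lfloor\rho(P,\beta)\rfloor ,
\end{equation}
which implies~\eqref{wind_rho}. The same description shows that $\wind^{<0}$ does not decrease under small perturbations of the path.

For $L,\Lambda>0$ we will use the following truncated form of~\eqref{hyp}:
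\begin{equation}\label{hypL}
T(P)>-\Lambda\,\wind(P)\qquad\text{for all }P\in\P(\lambda)\text{ with }T(P)\leq L .
\end{equation}

\begin{lemma}\label{lem_open}
The set of contact forms defining $\xi$ which satisfy~\eqref{hypL} is $C^\infty$-open.
\end{lemma}

\begin{proof}
Let $\lambda_n\to\lambda$, and let $P_n\in\P(\lambda_n)$ have period at most $L$. A subsequence converges to some $P\in\P(\lambda)$ with $T(P)\leq L$. Along it $T(P_n)\to T(P)$, and $\wind(P_n)\geq\wind(P)$ for large $n$.
\end{proof}

\subsection{Embedded contact homology}

We use $\Z/2$ coefficients and refer to~\cite{Hnotes} for the definitions. An orbit set is a finite collection $\alpha=\{(P_i,m_i)\}$ of distinct prime orbits with positive multiplicities. Its action is $\A(\alpha)=\sum m_iT(P_i)$.

If $\lambda$ is non-degenerate, $ECH_*(M,\lambda)$ will denote the homology of the complex generated by the \emph{null-homologous} orbit sets in which hyperbolic orbits have multiplicity one. It is graded by the ECH index $I$, with $I(\emptyset)=0$. Taubes~\cite{Ta} identifies it with the monopole Floer cohomology $\widehat{HM}{}^{-*}(M,\mathfrak s_\xi)$, and the identification respects absolute gradings~\cite{CG}. So we may write $ECH_*(M,\xi)$. Since $M$ is a rational homology sphere, this group has dimension at most one in every sufficiently large degree~\cite{KM}.

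For $0\neq\sigma\in ECH_*(M,\xi)$, let $c(\sigma,\lambda)$ be the least number such that $\sigma$ is represented by a sum of generators of action at most $c(\sigma,\lambda)$. These numbers satisfy
\begin{equation}\label{cont}
(\min f)\,c(\sigma,\lambda)\leq c(\sigma,f\lambda)\leq(\max f)\,c(\sigma,\lambda)
\end{equation}
for positive functions $f$, and they extend by continuity to degenerate forms.

\begin{theorem}[Cristofaro-Gardiner, Hutchings and Ramos~\cite{CGHR}]\label{thm_weyl}
Let $\lambda$ be any contact form defining $\xi$. If $\sigma_n\in ECH_*(M,\xi)$ are non-zero homogeneous classes with $I(\sigma_n)\to+\infty$, then $c(\sigma_n,\lambda)^2/I(\sigma_n)\to\vol(\lambda)$.
\end{theorem}

\subsection{Pseudo-holomorphic curves in cobordisms}

Let $X$ be an exact symplectic cobordism with convex boundary $(M,\lambda)$ and concave boundary $(M_-,\lambda_-)$, both forms being non-degenerate. Let $J$ be a generic cobordism-admissible almost complex structure on the completion of $X$. In particular, $J$ is generic on the two cylindrical ends.

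A holomorphic current is a finite sum $\sum d_kC_k$, with $d_k\geq1$, of distinct irreducible somewhere injective finite-energy curves. By exactness every $C_k$ has a positive end. A broken current consists of one current in the completion of $X$, together with finitely many currents in the symplectizations of $M$ and $M_-$, none of the latter being a union of trivial cylinders. Consecutive levels have matching orbit sets. The ECH index is additive over the levels, and each level in a symplectization has $I\geq1$, see~\cite[Proposition~3.7]{Hnotes}.

If $C$ is irreducible and somewhere injective, with genus $g$ and $n$ ends, then its Fredholm index is
\begin{equation}\label{fred}
\ind(C)=2g-2+n+2c_\beta(C)+\sum_{\rm positive}\mu_{CZ}(P_j,\beta)-\sum_{\rm negative}\mu_{CZ}(P_j,\beta).
\end{equation}
Here $c_\beta$ is the relative first Chern number. By genericity and by the index inequality of~\cite{Hindex},
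\begin{equation}\label{index_ineq}
0\leq\ind(C)\leq I(C).
\end{equation}

\begin{theorem}[Hutchings and Taubes~\cite{HT}; see {\cite[Theorem~3.5]{Hbeyond}} and~\cite{CG}]\label{thm_cob}
Let $A\in H_2(X,\partial X)$ satisfy $\partial A=0$. There is a map $\Phi_A:ECH_*(M,\lambda)\to ECH_*(M_-,\lambda_-)$ with the following properties.
\begin{itemize}
\item[i)] Under Taubes' isomorphism, $\Phi_A$ is the map on $\widehat{HM}{}^*$ induced by $X$ with a spin$^c$ structure determined by $A$.
\item[ii)] $\Phi_A$ is induced by a chain map $\phi$ such that, whenever $\langle\phi\alpha,\alpha_-\rangle\neq0$, there is a broken $J$-holomorphic current from $\alpha$ to $\alpha_-$ with homology class $A$ and ECH index zero.
\end{itemize}
\end{theorem}

Multiple covers in $X$ may have negative ECH index. The next statement rules them out. A prime elliptic orbit of period $T\leq L$ is \emph{$L$-negative} if its rotation angle, in turns, lies in $(-T/L,0)$ modulo $1$. It is \emph{$L$-positive} if the angle lies in $(0,T/L)$ modulo $1$. For a curve $C$, let $h(C)$ be the number of its ends at hyperbolic orbits. Let $e_L(C)$ be the total multiplicity of $L$-negative orbits at its positive ends and of $L$-positive orbits at its negative ends.

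\begin{theorem}[Hutchings~{\cite[Definition~4.3 and Proposition~4.6]{Hbeyond}}]\label{thm_tame}
Assume that every irreducible somewhere injective curve $C$ in the completion of $X$, whose orbit sets have action less than $L$, satisfies
\begin{equation}\label{tame}
2g(C)-2+\ind(C)+h(C)+2e_L(C)\geq0 .
\end{equation}
Then every current $\sum d_kC_k$ whose orbit sets have action less than $L$ has $I\geq0$. If equality holds then $I(C_k)=0$ for all $k$.
\end{theorem}

\section{Proof of Theorem~\ref{main1}}

Write $\kappa=\kappa(W)$. There is nothing to prove if $\kappa=0$, so assume $\kappa>0$.

\subsection{The case of prepared contact forms}

\begin{definition}
A contact form is \emph{$(L,\Lambda)$-prepared} if it is non-degenerate, satisfies~\eqref{hypL}, and each of its prime orbits of period at most $L$ is either positive hyperbolic or elliptic and $L$-negative.
\end{definition}

Choose $t_0\geq1$ and $A_0\in H_2(W;\Z)$ such that $A_0$ is rationally Poincar\'e dual to $-t_0c_1(W)$. For a positive multiple $t$ of $t_0$ put $A_t=(t/t_0)A_0$. Then
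\begin{equation}\label{At}
\langle c_1(W),A_t\rangle=\kappa t,\qquad A_t\cdot A_t=-\kappa t^2 .
\end{equation}
From now on $t$ is a multiple of $t_0$, so large that $ECH_*(M,\xi)$ has dimension at most one in degree
\[
I_t=\kappa t(t-1).
\]

\begin{proposition}\label{prop1}
There is a unique non-zero class $\sigma_t\in ECH_{I_t}(M,\xi)$. If $\lambda$ is $(L,\Lambda)$-prepared and $c(\sigma_t,\lambda)<L$, then
\[
c(\sigma_t,\lambda)\geq\Lambda\kappa t .
\]
\end{proposition}

The rest of this subsection proves Proposition~\ref{prop1}.

\subsubsection{The cobordism}

Let $\lambda$ be any non-degenerate contact form defining $\xi$. Rescale $W$ and attach a piece of the symplectization of $M$, so that the Liouville form restricts to $\lambda$ on the boundary. Remove the interior of a small irrational ellipsoid contained in a Darboux chart. After changing the Liouville form by an exact form near this chart, we get an exact cobordism $X$ from $(M,\lambda)$ to $(S^3,\lambda_E)$. It has $b_1(X)=b_2^+(X)=0$.

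All closed orbits of $\lambda_E$ are elliptic, so its ECH differential vanishes. We regard $A_t$ as a class in $H_2(X,\partial X)$, and we fix $J$ and the chain map $\phi$ of Theorem~\ref{thm_cob} for this class.

\subsubsection{Existence of broken currents}

\begin{lemma}\label{lem_class}
There is a non-zero class $\sigma_t\in ECH_{I_t}(M,\xi)$. Every cycle representing it contains a generator $\alpha$ with $\langle\phi\alpha,\emptyset\rangle\neq0$.
\end{lemma}

\begin{proof}
View $X$ as a smooth cobordism from $S^3$ to $M$. Both ends are rational homology spheres and $b_1(X)=b_2^+(X)=0$. Hence, for every spin$^c$ structure, $X$ induces an isomorphism on $\overline{HM}_*$, see~\cite[\S39.1]{KM} and~\cite[\S2]{KMOS}. The natural map $\widehat{HM}_*\to\overline{HM}_*$ commutes with cobordism maps, and it is injective for $S^3$. So the map $\widehat{HM}_*(S^3)\to\widehat{HM}_*(M)$ is injective. These groups are finite dimensional in each degree, so the map on cohomology is surjective. By Theorem~\ref{thm_cob}~i) there is a class $\sigma$ with $\Phi_{A_t}(\sigma)=[\emptyset]$.

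Suppose that $\langle\phi\alpha,\emptyset\rangle\neq0$, and let $B$ be the broken current given by Theorem~\ref{thm_cob}~ii). Since $H_2(\partial X)=0$, the relative homology class of $B$ is the sum of $A_t$ and the class of a $2$-chain in $M$ bounded by $\alpha$. These two summands have disjoint representatives. The definition of the ECH index and~\eqref{At} give
\[
0=I(B)=I(\alpha)+\langle c_1(W),A_t\rangle+A_t\cdot A_t=I(\alpha)-I_t .
\]
Because the differential of $\lambda_E$ vanishes, $z\mapsto\langle\phi z,\emptyset\rangle$ defines a linear functional on $ECH_*(M,\lambda)$. It takes the value $1$ on $\sigma$, and it vanishes in all degrees other than $I_t$. The component of $\sigma$ in degree $I_t$ has the required properties.
\end{proof}

By the choice of $t$, the class $\sigma_t$ is the only non-zero class in its degree. In particular it does not depend on $\lambda$.

\subsubsection{Tameness}

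From here on $\lambda$ is $(L,\Lambda)$-prepared.

\begin{lemma}\label{lem_tame}
The hypothesis of Theorem~\ref{thm_tame} holds for $X$.
\end{lemma}

\begin{proof}
Let $C$ be a curve as in that theorem. It has a positive end, and $\ind(C)\geq0$. If some positive end is elliptic then $e_L(C)\geq1$, and~\eqref{tame} follows.

Otherwise $h(C)\geq1$. All hyperbolic ends of $C$ are positive hyperbolic, so they have even Conley-Zehnder index, while elliptic ends have odd index. Then~\eqref{fred} gives $\ind(C)\equiv h(C)$ mod $2$. Hence $\ind(C)+h(C)\geq2$, and~\eqref{tame} follows again.
\end{proof}

\subsubsection{Chern numbers and winding numbers}

Let $\mathbf c\in H^2(X,\partial X;\Q)$ be the unique lift of $c_1(X)$. It is represented by $1/N$ times the zero set of a generic section of $(\det_\C TX)^{\otimes N}$ which does not vanish on $\partial X$. Along $M$ this bundle is $\xi^{\otimes N}$. Consequently, if $C$ has positive ends at $P_1,\dots,P_n$ and no negative ends, then
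\begin{equation}\label{chern}
\langle\mathbf c,[C]\rangle=c_\beta(C)+\sum_{j=1}^nw(P_j,\beta).
\end{equation}

\begin{lemma}\label{lem_index}
Let $C$ be an irreducible somewhere injective curve with positive ends at $P_1,\dots,P_n$, no negative ends, and $\ind(C)\leq0$. Then
\[
\langle\mathbf c,[C]\rangle\leq-\sum_{j=1}^n\wind(P_j).
\]
\end{lemma}

\begin{proof}
By~\eqref{chern},
\[
m:=\langle\mathbf c,[C]\rangle+\sum_j\wind(P_j)=c_\beta(C)+\sum_j\wind^{<0}(P_j,\beta)
\]
is an integer. From~\eqref{fred} and $\mu_{CZ}\geq2\wind^{<0}$ we get $0\geq\ind(C)\geq n-2+2m$. Since $n\geq1$ this gives $2m\leq1$, hence $m\leq0$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop1}}

The first assertion was proved above. Represent $\sigma_t$ by generators of action at most $c(\sigma_t,\lambda)<L$. By Lemma~\ref{lem_class} and Theorem~\ref{thm_cob}, one of them, say $\alpha$, is the positive orbit set of a broken current $B$ with no negative ends, with class $A_t$ and with $I(B)=0$.

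All orbit sets appearing in $B$ have action at most $\A(\alpha)<L$. By Lemma~\ref{lem_tame} and Theorem~\ref{thm_tame}, the level of $B$ in the completion of $X$ has $I\geq0$. Any other level would have $I\geq1$, so there are no other levels. Thus $B=\sum d_kC_k$ is a current from $\alpha$ to the empty set, and $I(C_k)=0$ for all $k$. By~\eqref{index_ineq}, $\ind(C_k)=0$.

Let $P_{k,j}$ be the asymptotic limits of $C_k$. Using~\eqref{At}, Lemma~\ref{lem_index} and~\eqref{hypL}, we obtain
\[
\kappa t=\sum_kd_k\langle\mathbf c,[C_k]\rangle\leq-\sum_{k,j}d_k\,\wind(P_{k,j})\leq\frac1\Lambda\sum_{k,j}d_k\,T(P_{k,j})=\frac{\A(\alpha)}{\Lambda}.
\]
Since $\A(\alpha)\leq c(\sigma_t,\lambda)$, the proposition is proved. \qed

\subsection{The general case}

The following statement is proved in the appendix.

\begin{proposition}\label{prop_prepare}
If $\lambda$ satisfies~\eqref{hypL}, then there are positive functions $f$, arbitrarily $C^0$-close to $1$, such that $f\lambda$ is $(L,\Lambda)$-prepared.
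\end{proposition}

Let $\lambda$ and $\Lambda$ be as in Theorem~\ref{main1}. Fix $t$, a number $L>c(\sigma_t,\lambda)$ and $0<\Lambda'<\Lambda$. Periods are positive, so~\eqref{hyp} implies~\eqref{hypL} with $\Lambda'$ in place of $\Lambda$. Choose $f$ such that $f\lambda$ is $(L,\Lambda')$-prepared. By~\eqref{cont}, $c(\sigma_t,f\lambda)<L$ when $f$ is close to $1$. Proposition~\ref{prop1} then gives $c(\sigma_t,f\lambda)\geq\Lambda'\kappa t$. Letting $f\to1$ and $\Lambda'\to\Lambda$ we find
\[
c(\sigma_t,\lambda)\geq\Lambda\kappa t .
\]
This holds for all large multiples $t$ of $t_0$. By Theorem~\ref{thm_weyl},
\[
\vol(\lambda)=\lim_{t\to\infty}\frac{c(\sigma_t,\lambda)^2}{\kappa t(t-1)}\geq\kappa\Lambda^2 .
\]
If no orbit had negative winding number then~\eqref{hyp} would hold for all $\Lambda$, which is impossible when $\kappa>0$. This gives the second formulation and completes the proof of Theorem~\ref{main1}. \qed

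\section{Proof of Theorem~\ref{main2}}

Consider the lattice $\mathcal N=\Z^2+\Z\cdot(1/p,q/p)$. For $u\in\R^2$ write $|u|_1=u_1+u_2$. Let $G$ be a smooth arc in the quadrant $\R^2_{\geq0}\setminus\{0\}$ joining the two axes, whose outward normal has positive coordinates everywhere. The hypersurface
\[
\{z\in\C^2:(\pi|z_1|^2,\pi|z_2|^2)\in G\}
\]
is star-shaped, and it induces a contact form $\lambda_G$ on $(L(p,q),\xi_0)$. The volume of $\lambda_G$ is $2/p$ times the area enclosed by $G$ and the axes.

Normalize the outward normal $\nu$ at $y\in G$ by $\langle\nu,y\rangle=1$. Over $y$ the Reeb flow rotates $z_j$ at the rate of $\nu_j$ turns per unit time. A closed orbit $P$ of period $T$ over $y$ has $\rho(P)=T|\nu|_1$, see for instance~\cite{GHR}. If $P$ is contractible then $T\nu_j$ is a positive integer for some $j$. Hence $\rho(P)>1$, and $\lambda_G$ is dynamically convex.

\begin{lemma}\label{lem_toric}
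For every closed orbit $P$ of $\lambda_G$ over $y\in G$ there is $u\in\mathcal N$, with positive coordinates, such that $T(P)=\langle u,y\rangle$ and $\wind(P)\geq|u|_1-1$.
\end{lemma}

\begin{proof}
If $y$ is an interior point of $G$, take $u=T\nu$ and use~\eqref{wind_rho}.

Suppose that $y=(y_1,0)$; the other endpoint is treated in the same way. Put $u_1=T\nu_1$. The numbers $u_2$ with $(u_1,u_2)\in\mathcal N$ form a coset of $\Z$, and we take the smallest one with $u_2\geq T\nu_2$. The vector $e^{2\pi iu_2s/T}\partial_{z_2}$, $s\in[0,T]$, defines a trivialization $\beta$ along $P$. We have $\rho(P,\beta)=T\nu_2-u_2\in(-1,0]$, and therefore $w(P,\beta)=-|u|_1$. By~\eqref{wind_bounds}, $\wind(P)\geq|u|_1-1$. Finally $\langle u,y\rangle=T\nu_1y_1=T$.
\end{proof}

It follows that $\lambda_G$ satisfies~\eqref{hyp} with $\Lambda=1$ as soon as $G$ is contained in
\[
\Pi=\{y:\langle u,y\rangle\geq1-|u|_1\ \text{ for all non-zero }u\in\mathcal N\cap\R^2_{\geq0}\}.
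\]
We now compute the area of $\R^2_{\geq0}\setminus\Pi$. By the theory of Hirzebruch-Jung continued fractions~\cite[\S2.6]{Fu}, the semigroup $\mathcal N\cap\R^2_{\geq0}$ is generated by vectors
\[
v_0=(0,1),\quad v_1=(1,q)/p,\quad\dots,\quad v_r=(q',1)/p,\quad v_{r+1}=(1,0).
\]
They satisfy $v_{i-1}+v_{i+1}=b_iv_i$, and any two consecutive ones form a basis of $\mathcal N$. Put $a_i=1-|v_i|_1$. Then $a_0=a_{r+1}=0$ and
\begin{equation}\label{ai}
a_{i-1}+a_{i+1}-b_ia_i=2-b_i,\qquad1\leq i\leq r .
\end{equation}
Let $E_1,\dots,E_r$ be the exceptional spheres of the minimal resolution. Since $\langle c_1,E_i\rangle=2-b_i$, equation~\eqref{ai} says that $\sum a_iE_i$ is Poincar\'e dual to $c_1$. Hence
\begin{equation}\label{kappa_sum}
\kappa(p,q)=\sum_{i=1}^ra_i(b_i-2).
\end{equation}
Together with $\sum(b_i-2)v_i=v_0-v_1-v_r+v_{r+1}$, this also proves~\eqref{kappa_pq}. As $q\neq p-1$, some $b_i$ is at least $3$. The inverse of the intersection matrix has negative entries, so $a_1,\dots,a_r>0$.

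The inequality defining $\Pi$ can be written as $\langle u,y+(1,1)\rangle\geq1$, which is preserved under sums of vectors $u$. So $\Pi$ is cut out by the inequalities $\langle v_i,y\rangle\geq a_i$, $0\leq i\leq r+1$. The linear coordinates $(\langle v_i,y\rangle,\langle v_{i+1},y\rangle)$ divide areas by $p$. In them, the constraints with indices $i\pm1$ cut the line $\langle v_i,y\rangle=a_i$ in the segment
\[
F_i=\{a_i\}\times[a_{i+1},\,b_ia_i-a_{i-1}],
\]
whose length is $b_i-2\geq0$ by~\eqref{ai}. Thus $F_1,\dots,F_r$ form a convex polygonal arc joining the two axes, and this arc is the boundary of $\Pi$ in the quadrant. The triangle with vertex at the origin and base $F_i$ has area $p\,a_i(b_i-2)/2$. By~\eqref{kappa_sum}, the area of $\R^2_{\geq0}\setminus\Pi$ is $p\,\kappa(p,q)/2$.

The normals $v_1,\dots,v_r$ have positive coordinates. So we can approximate the polygonal arc by arcs $G\subset\Pi$ of the kind considered above, and then $\vol(\lambda_G)\to\kappa(p,q)$. Theorem~\ref{main2} is proved. \qed

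\appendix

\section{Proof of Proposition~\ref{prop_prepare}}

Local changes of the type of a closed orbit are a familiar device in embedded contact homology; for example, Colin, Ghiggini and Honda~\cite{CGH} use them to remove elliptic orbits. We go in the opposite direction, and we must check that no winding number is lowered.

By Lemma~\ref{lem_open} we may assume that $\lambda$ is non-degenerate. Call a prime orbit of period at most $L$ \emph{defective} if it is negative hyperbolic, or elliptic but not $L$-negative.

\begin{lemma}\label{lem_local}
Let $\lambda$ be non-degenerate and satisfy~\eqref{hypL}, and let $P=(x,T)$ be defective. There are forms $\lambda_\epsilon=f_\epsilon\lambda$, with $f_\epsilon\to1$ in $C^1$ and with $f_\epsilon-1$ supported in tubes shrinking to $x(\R)$, such that the following hold for small $\epsilon>0$.
\begin{itemize}
\item[i)] $\lambda_\epsilon$ satisfies~\eqref{hypL}.
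\item[ii)] $x(\R)$ is an elliptic orbit of $\lambda_\epsilon$. It is $L$-negative if $P$ is elliptic.
\item[iii)] No other closed orbit of $\lambda_\epsilon$ of period at most $\min\{L,3T/2\}$ meets the support of $f_\epsilon-1$.
\end{itemize}
\end{lemma}

\subsection{Coordinates}

Set $\varsigma=1$ if $P$ is elliptic and $\varsigma=-1$ if it is negative hyperbolic. Identify $\R^2$ with $\C$, and write $\psi^\theta_K$ for the flow of $\dot z=i\nabla K(z)$. The linearized return map of $P$ is conjugate in $SL_2(\R)$ to $\varsigma\psi_Q^1$, where
\[
\begin{aligned}
&Q=\pi a|z|^2,&&a\in(0,1)\setminus\Q,&&\text{if }\varsigma=1,\\
&Q=\tfrac a2(z_2^2-z_1^2),&&a>0,&&\text{if }\varsigma=-1.
\end{aligned}
\]
Hence there is a symplectic frame $e(\theta)$ of $\xi$ along $x(T\theta)$, with $e(\theta+1)=\varsigma e(\theta)$, in which the linearized flow is $\psi_Q^\theta$.

Consider the quotient of $\R\times\R^2$ by $(\theta+1,z)\sim(\theta,\varsigma z)$, with the contact form $\lambda_0=d\theta+\frac12(z_1dz_2-z_2dz_1)$. The contact neighborhood theorem~\cite[\S2.5]{Ge} identifies a neighborhood of $x(\R)$ with a neighborhood of $\{z=0\}$. It takes $x(T\theta)$ to $(\theta,0)$, and $e$ to a constant multiple of the coordinate frame. Write $\lambda=T\lambda_0/H$. For any positive function $H$, the Reeb vector field of $\lambda_0/H$ is
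\begin{equation}\label{reeb}
\dot\theta=H-\tfrac12\langle z,\nabla H\rangle,\qquad\dot z=i\nabla H+\tfrac12(\partial_\theta H)z,
\end{equation}
where $\nabla$ is the gradient in $z$. By our choice of coordinates, $H=1+Q(z)+O(|z|^3)$.

We will choose an even function $K$ on $\R^2$ which equals $Q$ outside a compact set, and define
\[
H_\epsilon=H+\epsilon^2(K-Q)(z/\epsilon),\qquad\lambda_\epsilon=T\lambda_0/H_\epsilon .
\]
Then $\lambda_\epsilon\to\lambda$ in $C^1$, and $\{z=0\}$ remains a closed orbit. A \emph{model orbit of order $k$} is a solution of $\dot\zeta=i\nabla K(\zeta)$ with $\zeta(k)=\varsigma^k\zeta(0)$. We compare its linearized flow over $[0,k]$ with that of $P^k$, using the same trivialization for both. We will arrange that:
\begin{itemize}
\item[a)] The only model orbit of order $1$ is $\zeta\equiv0$. It is elliptic and non-degenerate, and if $\varsigma=1$ its rotation angle lies in $(1-T/L,1)$.
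\item[b)] The number $\wind^{<0}$ of a model orbit of order $k$ is at least that of $P^k$.
\end{itemize}
By~\eqref{wind_bounds}, property b) holds for any model orbit whose rotation number is strictly larger than that of $P^k$.

\subsection{The elliptic model}

Since $P$ is defective, $a\leq1-T/L$. Choose $b\in(1-T/L,1)$. Let $K$ be radial and equal to $Q$ outside a compact set, with the following property. Its flow rotates each circle centered at the origin at a rate $v\in[a,b]$, in turns per unit time, and $v=b$ near the origin.

A non-zero model orbit of order $k$ has $kv\in\Z$. Hence $k\geq2$, and its rotation number is $kv$. Since $ka\notin\Z$ we have $kv>ka$. The origin has rotation number $kb>ka$. This proves a) and b).

\subsection{The negative hyperbolic model}

Fix $\eta>0$ with $a\eta<\pi^2$. Choose an even function $U:\R\to\R$ with $U''\leq\eta$ and $U(s)=-as^2/2$ for $|s|\geq1$, whose only critical points are a non-degenerate minimum at $0$ and non-degenerate maxima at $\pm s_0$. Let $\chi$ be an even compactly supported function equal to $1$ on $[-1,1]$, and put
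\[
K(z)=Q(z)+\chi(z_2/R)\left(U(z_1)+\tfrac a2z_1^2\right).
\]
For large $R$ the derivative $\partial K/\partial z_2$ has the sign of $z_2$. So the critical points of $K$ are a center at the origin and two saddles at $(\pm s_0,0)$.

A non-constant periodic solution encloses critical points of total index one, so it encloses only the origin. It crosses the segment between the origin and a saddle, hence $K<U(s_0)$ along it. For large $R$ we have $K\geq U(s_0)$ on the boundary of the rectangle $\{|z_1|\leq s_0,\ |z_2|\leq R\}$. The solution therefore stays inside this rectangle, where
\[
\dot z_1=-az_2,\qquad\dot z_2=U'(z_1),\qquad0<U'(z_1)/z_1\leq\eta .
\]
In the coordinates $(\sqrt\eta\,z_1,\sqrt a\,z_2)$ its angular velocity lies in $(0,\sqrt{a\eta}]$. Thus it turns in the positive direction, and its minimal period is larger than $2$. The same holds for the linearized flow at the origin.

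A model orbit of order $1$ is $2$-periodic, so it is constant. It must be the origin, because $z\mapsto-z$ exchanges the saddles. The linearization of $-\psi_K^1$ at the origin is conjugate to a rotation by an angle in $(1/2,1)$. This proves a).

In the frame $e$ the orbit $P^k$ has rotation number $0$. The origin and the non-constant model orbits have positive rotation number in this frame. For the latter, this is seen by following the solution $\dot\zeta$ of the linearized equation. The saddles are model orbits only for even $k$. They are then positive hyperbolic with rotation number $0$, so they have the same index as $P^k$. This proves b).

\subsection{Proof of Lemma~\ref{lem_local}}

Item ii) follows from a) and~\eqref{reeb}. Closed orbits of $\lambda_\epsilon$ which avoid the support of $f_\epsilon-1$ are orbits of $\lambda$, with the same invariants.

Let $\epsilon\to0$ along a sequence, and let $P_\epsilon$ be closed orbits of $\lambda_\epsilon$ of period at most $L$ which meet the support. The Reeb vector fields converge uniformly. So, after passing to a subsequence, $P_\epsilon\to P^k$ for some $k$ with $kT\leq L$. Write $P_\epsilon$ as the graph of a function $z_\epsilon(\theta)$ with $z_\epsilon(k)=\varsigma^kz_\epsilon(0)$, and let $r_\epsilon=\max|z_\epsilon|\to0$. By~\eqref{reeb},
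\[
\frac{dz_\epsilon}{d\theta}=i\nabla Q(z_\epsilon)+O(|z_\epsilon|^2)+O(\epsilon).
\]
If $r_\epsilon/\epsilon$ were unbounded, a subsequence of $z_\epsilon/r_\epsilon$ would converge to a non-zero solution of $\dot z=i\nabla Q(z)$ with $z(k)=\varsigma^kz(0)$. This contradicts the non-degeneracy of $P^k$.

So $\zeta_\epsilon=z_\epsilon/\epsilon$ is bounded. In the coordinate $\zeta=z/\epsilon$, the equation for $d\zeta/d\theta$ given by~\eqref{reeb} converges in $C^1_{\rm loc}$ to $d\zeta/d\theta=i\nabla K(\zeta)$. A subsequence of $\zeta_\epsilon$ therefore converges to a model orbit of order $k$, together with the linearized flows. By b) and lower semicontinuity, $\wind(P_\epsilon)\geq\wind(P^k)$ for small $\epsilon$ in this subsequence. Since $T(P_\epsilon)\to kT>-\Lambda\,\wind(P^k)$, item i) follows.

If moreover $T(P_\epsilon)\leq3T/2$, then $k=1$. By a) the limit is the non-degenerate model orbit $\zeta\equiv0$. The implicit function theorem shows that $P_\epsilon$ is the orbit $\{z=0\}$ for small $\epsilon$. This proves iii). \qed

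\subsection{Conclusion}

Let $\tau>0$ be a lower bound for the periods of the defective orbits, and put $\tau'=\min\{L,4\tau/3\}$. There are finitely many defective orbits of period at most $\tau'$. Count them with weight $2$ if they are negative hyperbolic and with weight $1$ if they are elliptic.

Apply Lemma~\ref{lem_local} to one of them. By ii) and iii), the closed orbits of $\lambda_\epsilon$ of period at most $\tau'$ are non-degenerate, and the weighted count has dropped. Now perturb $\lambda_\epsilon$ slightly in $C^\infty$ to a non-degenerate form. Condition~\eqref{hypL} persists by Lemma~\ref{lem_open}. The weighted count does not increase, because being positive hyperbolic, negative hyperbolic, elliptic or $L$-negative are open conditions.

We take all perturbations so small that the defective orbits keep periods larger than $8\tau/9$, so that iii) continues to cover all periods up to $\tau'$. After finitely many steps no defective orbit has period at most $\tau'$. If $\tau'<L$ we repeat the procedure with $4\tau/3$ in place of $\tau$. Finitely many rounds remove all defective orbits. Each step multiplies the contact form by a function as $C^0$-close to $1$ as we wish, and Proposition~\ref{prop_prepare} follows. \qed

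\end{document}
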